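\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{defin}[thm]{Definition}
\newcommand{\bA}{\mathbb A}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bW}{\mathbb W}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sD}{\mathcal D}\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}\newcommand{\sO}{\mathcal O}
\newcommand{\sW}{\mathcal W}\newcommand{\sY}{\mathcal Y}
\newcommand{\sZ}{\mathcal Z}\newcommand{\fL}{\mathfrak L}
\newcommand{\cS}{\mathsf S}\newcommand{\cC}{\mathsf C}
\newcommand{\cW}{\mathsf W}
\newcommand{\Coh}{\mathsf{Coh}}\newcommand{\IndCoh}{\mathsf{IndCoh}}
\newcommand{\Mod}{\text{--}\mathsf{mod}}
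\newcommand{\no}[1]{{:}#1{:}}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Op}{Op}\DeclareMathOperator{\LocSys}{LocSys}
\DeclareMathOperator*{\colim}{colim}

\title{Hecke theory in the de Rham setting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the whole category of critical level representations of
$\widehat{\mathfrak{sl}}_2$ by coherent sheaves, with no restriction on
ramification or central character. The relevant space classifies an oper on
the punctured disc, a rank one local system, and a flat section of their
tensor product. We prove the same theorem in every rank $n$, with the
subregular $\sW$-algebra of $\mathfrak{sl}_n$ on the automorphic side. Rank
one is the de Rham Tate's thesis of Hilburn and Raskin, of which we obtain a
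short new proof. In higher rank, the result is a non-abelian, arbitrarily
ramified prediction of $S$-duality, attached to the standard $L$-function of
$GL_n\times GL_1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}

The ground field is $k=\mathbb C$, and $n\geq 1$ is an integer.

Let $\sY_n$ be the moduli space of triples consisting of an
$\mathfrak{sl}_n$-oper $\chi$ on the punctured disc, a rank one local system
$\ell$, and a flat section of $\chi\otimes\ell$. In coordinates:
\[
\sY_n=\{(L,f)\mid L=\partial^n+a_1\partial^{n-1}+\dots+a_n,\quad Lf=0\}/\fL\Gm,
\]
where $a_i$ and $f$ are Laurent series.

Let $\sW_n$ be the $\sW$-algebra of $\mathfrak{sl}_n$ at the critical level
attached to the subregular nilpotent orbit. Thus $\sW_2$ is the affine vertex
algebra of $\mathfrak{sl}_2$, and $\sW_3$ is the Bershadsky--Polyakov algebra.
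As usual in this series, $\sW_1$ is the $\beta\gamma$-system.

\begin{thm}[Thm. \ref{t:precise}]\label{t:main}
For every $n\geq1$, there is an equivalence of DG categories:
\[
\Phi:\IndCoh^*(\sY_n)\simeq \sW_n\Mod.
\]
It matches functions on opers with the Feigin--Frenkel center, and it is
compatible with local class field theory in the sense of Proposition \ref{p:cft}.
\end{thm}

Both sides are compactly generated renormalizations of derived categories;
see Definitions \ref{d:indcoh} and \ref{d:wmod}. For $n=2$, the right hand
side is the Kac--Moody category of Frenkel--Gaitsgory \cite{FG2}, so we obtain:

\begin{thm}\label{t:sl2}
There is an equivalence
$\widehat{\mathfrak{sl}}_2\Mod_{crit}\simeq\IndCoh^*(\sY_2)$.
\end{thm}

\begin{rem}
For $n=1$, the right hand side of Theorem \ref{t:main} is $D^!(\fL\bA^1)$, and
we recover the equivalence of Hilburn--Raskin \cite{HR}. Our proof does not use
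their theorem. In arithmetic terms, the passage from $n=1$ to general $n$ is the
passage from Tate's thesis to the local theory of Hecke, Jacquet--Langlands and
Jacquet--Piatetski-Shapiro--Shalika. The functional equation appears in
Corollary \ref{c:fe}.
\end{rem}

\begin{rem}
The functor is explicit: a sheaf is sent to a complex of free field modules,
whose differential is the screening operator defined by the flat section. It
is not $t$-exact.
\end{rem}

\subsection{Relation with $3d$ mirror symmetry}

This subsection is motivation, and is not used in the proofs.

\subsubsection{}
Suppose $X$ and $X^\star$ are mirror dual for Langlands dual groups $G$ and
$\check G$. Local geometric Langlands should then match $D(\fL X)$ with
ind-coherent sheaves on $\mathrm{Maps}(\mathring D_{dR},X^\star/\check G)$; see
\cite[\S1.2]{HR} and \cite{BZSV}. Unless $G$ is a torus, this assertion is
phrased in terms of a conjectural correspondence.

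One gets an unconditional statement by pairing with a second pair of matching
objects. The customary choice is to take spherical or Iwahori invariants, which
discards all irregular local systems. We pair instead with
$\widehat{\mathfrak g}\Mod_{crit}$, whose expected counterpart is
$\IndCoh(\Op_{\check G})$ \cite{FG1}. For $GL_n$, every local system on the
punctured disc has a cyclic vector, so no Langlands parameter is lost.

\begin{example}[Gaiotto--Witten]
According to \cite{GW}, the mirror of $X=GL_2$ is $\bA^2/\Gm$. This amounts to
a conjectural formula for the kernel of local geometric Langlands in rank two.
Its pairing with Kac--Moody modules is Theorem \ref{t:sl2}, after removing the
center of $GL_2$. Hilburn and Raskin point out that the formula does not display
the loop group symmetry that such a kernel must have. Theorem \ref{t:sl2}
supplies it over opers: by transport of structure from \cite{R2}, the group
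$\fL PGL_2$ acts strongly on $\IndCoh^*(\sY_2)$ at the critical level.
\end{example}

\begin{example}[Rankin--Selberg]
The standard representation of $GL_n\times GL_1$ is expected to be dual to the
generalized Whittaker model for the partition $(n-1,1)$. The corresponding
reduction of the Kac--Moody algebra is $\sW_n$, which leads to Theorem
\ref{t:main}.
\end{example}

\subsubsection{The scope of this paper}
To our knowledge, these are the first local equivalences in this program that
involve a non-abelian group and all irregular singularities. We work over the
space of opers, and make no assertion about descent to $\LocSys_{GL_n}$. For
$n\geq3$, we take $\sW_n\Mod$ as the automorphic category. We do not prove its
expected comparison with a categorical Whittaker model, which is the subregular
analogue of \cite{R1}.

\subsubsection{Some references}
Our proof combines two ideas that have a history.

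The first is the Kazama--Suzuki construction, which trades $\sW_n$ for a
superalgebra by tensoring with free fermions. It was applied to module
categories in \cite{FST}. At the critical level, Adamovi\'c \cite{Ad} realized
$\widehat{\mathfrak{sl}}_2$ in terms of a Clifford algebra, and
Genra--Kuwabara \cite{GK} proved his conjectured extension to $\sW_n$. We need a
version for all smooth modules, which we prove in \S\ref{s:w}.

The second is the proposal of Costello--Gaiotto \cite{CG} that symplectic
fermions coupled to a connection govern the $B$-twisted hypermultiplet; see also
\cite{CCG,BCDN}. Our \S\ref{s:functor} and \S\ref{s:ff} establish a form of this
for opers with poles of any order. The mechanism is
Bernstein--Gelfand--Gelfand duality between complete intersections of quadrics
and Clifford algebras. Screening operators for $\sW_n$ at generic level appear in
\cite{FS,Fe}. The statements of \S\ref{s:geom} are modeled on the rank one
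statements in \cite{HR}.

\subsubsection{Related works}
Spectral descriptions and localization theorems at the critical level are known
for spherical and Iwahori equivariant modules \cite{FG3,FG2}, and for regular
central characters \cite{R3,RY}. Non-abelian mirror dual pairs are studied at the
unramified level in \cite{BFGT}, and at the Iwahori level in \cite{LPY}. The Hecke
period is treated globally, without ramification, in \cite{FW}, and on the
Fargues--Fontaine curve in \cite{TL}.

\subsection{Outline of the paper}

In \S\ref{s:geom}, we find generators for coherent sheaves on bounded pieces of
$\sY_n$. In \S\ref{s:coh}, we define $\IndCoh^*(\sY_n)$ and compute maps out of
these generators. In \S\ref{s:w}, we identify $\sW_n$-modules with gauge
equivariant modules over the Clifford algebra of $L$. The functor $\Phi$ is
constructed in \S\ref{s:functor} and compared with class field theory in
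\S\ref{s:cft}. We show that it is fully faithful in \S\ref{s:ff}, and conclude in
\S\ref{s:main}.

\subsection{Conventions}

We write $K=k((t))$, $O=k[[t]]$ and $\partial=d/dt$, and also regard $K$ and $O$
as indschemes. The coefficient of $t^{-1}$ is denoted by $\Res$. We put
$\fL\Gm=K^\times$, $\fL^+\Gm=O^\times$ and $U=1+tO$. Derived categories are DG
categories, and a subcategory \emph{generated} by some objects is the thick
subcategory that they generate. Square brackets denote free supercommutative
algebras.

A \emph{field} on a vector space $M$ is a series of operators $A(z)$ with
$A(z)v\in M((z))$ for all $v$. We expand $(z-w)^{-1}$ in powers of $w/z$ and
$(w-z)^{-1}$ in powers of $z/w$. Their sum is $\delta(z-w)$.

\section{Geometry of the spectral side}\label{s:geom}

\subsection{Overview}

The space $\sY_n$ is built from schemes whose singularities are of infinite
type. We show that they have uniformly bounded Tor dimension over their finite
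type truncations. This reduces the study of their coherent sheaves to a
Noetherian d\'evissage.

\subsection{Definition of $\sY_n$}\label{ss:def}

Let $\sD$ be the indscheme of operators
$L=\partial^n+a_1\partial^{n-1}+\dots+a_n$ with $a_i\in K$. Each can be written
uniquely as:
\begin{equation}\label{eq:L}
L=\sum_{i=0}^n s_i\,(\partial+\omega)^{n-i},\qquad s_0=1,\quad s_1=0.
\end{equation}
The group $\fL\Gm$ acts on $\sD\times K$ by $g\cdot(L,f)=(gLg^{-1},gf)$. This
fixes the oper $\chi=\sum s_i\partial^{n-i}$ and sends $\omega$ to $\omega-g'/g$.
Hence $\sD/\fL\Gm=\Op_{\mathfrak{sl}_n}\times\LocSys_{\Gm}$.

For $N\geq1$, define $\sD^{\leq N}$ by $a_i\in t^{-Ni}O$, or equivalently by
$\omega\in t^{-N}O$ and $s_i\in t^{-Ni}O$. For $r\in\bZ$, let $\sZ_{N,r}$ be the
\emph{derived} zero locus of:
\[
\sD^{\leq N}\times t^rO\to t^{r-nN}O,\qquad (L,f)\mapsto Lf.
\]
The colimit of these, as $N\to\infty$ and $r\to-\infty$, is the derived zero
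locus $\sY_n'\subset\sD\times K$ of $Lf$. We set $\sY_n=\sY'_n/\fL\Gm$. The element
$t^r\in\fL\Gm$ identifies $\sZ_{N,0}$ with $\sZ_{N,r}$.

A superscript $\flat$ indicates the locus $\omega\in t^{-1}k[t^{-1}]$. Since
$g\mapsto g'/g$ is an isomorphism $U\to O$, the action gives:
\begin{equation}\label{eq:slice}
\sZ_{N,r}=U\times\sZ^\flat_{N,r},\qquad
\sZ_{N,r}/\fL^+\Gm=\sZ^\flat_{N,r}/\Gm.
\end{equation}

\subsection{Flatness results}

Fix $N$. Put $\tilde a_i=t^{Ni}a_i\in O$ and $\tilde a_0=1$, so that:
\[
\tilde L:=t^{nN}L=\sum_{i=0}^n\tilde a_i\,t^{N(n-i)}\partial^{n-i}.
\]
This operator preserves each $t^sO$, and its action on $O/t^m$ depends only on the
$\tilde a_i$ modulo $t^m$. For $0\leq s\leq m$, let $Z_{m,s}$ be the derived zero
locus of:
\[
(O/t^m)^n\times t^sO/t^m\to t^sO/t^m,\qquad(\tilde a_i,f)\mapsto\tilde Lf.
\]
We write $f=\sum f_it^i$.

\begin{lem}\label{l:strata}
Each $Z_{m,s}$ is classical. For $s<m$, the complement
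$Z_{m,s}\setminus Z_{m,s+1}=\{f_s\neq0\}$ is smooth and affine.
\end{lem}

\begin{proof}
Where $f_s\ne0$, we may divide the equation by $f$. It then expresses $\tilde a_n$
modulo $t^{m-s}$ in terms of the other variables. So this locus is smooth of
dimension $nm$, and so is $Z_{m,m}=(O/t^m)^n$. Thus $Z_{m,s}$ has dimension $nm$.
It is cut out by $m-s$ equations in an affine space of dimension $nm+m-s$, so it is
a complete intersection.
\end{proof}

We have $\sZ_{N,s}=\lim_mZ_{m,s}$ for $s\ge0$. Using \eqref{eq:slice}, we deduce:

\begin{cor}\label{c:cl}
The schemes $\sZ_{N,r}$ and $\sZ^\flat_{N,r}$ are classical.
\end{cor}

Let $A_m$ and $A=\colim A_m$ be the rings of functions on $Z_{m,0}$ and $\sZ_{N,0}$.
The scheme $\sZ_{N,s}$ is obtained from $Z_{m,s}$ by adjoining variables and derived
equations that do not depend on $s\leq m$. Therefore:
\begin{equation}\label{eq:bc}
A\otimes^L_{A_m}\sO_{Z_{m,s}}=\sO_{\sZ_{N,s}}.
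\end{equation}

\begin{lem}\label{l:tor}
For every $m$, the Tor dimension of $A$ over $A_m$ is at most $nN$.
\end{lem}

\begin{proof}
It suffices to prove this for $A_{m'}$, where $m'>m$. Adjoining the new coefficients
of the $\tilde a_i$ gives a scheme $B=Z_{m,0}\times(t^mO/t^{m'})^n$ that is flat over
$Z_{m,0}$. Over $B$, the scheme $Z_{m',0}$ is the derived zero locus of an affine
linear endomorphism of $t^mO/t^{m'}$ with linear part $\tilde L$. Its derived fiber at
a point of $B$ has homology only in degrees up to the corank of $\tilde L$ on
$t^mO/t^{m'}$. Tor dimension over a Noetherian ring is detected on residue fields, so
we only need to bound this corank.

Write $\tilde L=\sum_{j\geq0}t^jp_j(t\partial)$ with $\deg p_j\leq n$. The polynomial
$p_{n(N-1)}$ has degree exactly $n$, so the first nonzero $p_j$ has $j\leq n(N-1)$. We
have $\tilde Lt^i=p_j(i)t^{i+j}+\cdots$, and $p_j$ has at most $n$ roots. So the corank
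is at most $j+n\leq nN$.
\end{proof}

\subsection{Generators}

The $\Gm$-action gives our rings a grading by \emph{weight}, with the $f_i$ of weight
$1$. The twist $(p)$ lowers weights by $p$. A complex of graded modules is
\emph{coherent} if it is cohomologically bounded and has a bounded above resolution by
finitely generated free graded modules. This defines $\Coh(\sZ^\flat_{N,r}/\Gm)$.

\begin{prop}\label{p:gens}
The category $\Coh(\sZ^\flat_{N,r}/\Gm)$ is generated by the sheaves
$\sO_{\sZ^\flat_{N,s}}(p)$ for $s\geq r$ and $p\in\bZ$.
\end{prop}

\begin{proof}
We may take $r=0$. By \eqref{eq:slice}, it suffices to treat $\sZ_{N,0}/\Gm$: pull back
along the flat projection, and then apply derived restriction to $1\in U$. The listed
sheaves are coherent by \eqref{eq:bc}.

\emph{Step 1.} We claim that $\Coh(Z_{m,s}/\Gm)$ is generated by the twists of the
$\sO_{Z_{m,s'}}$ with $s'\geq s$. This is clear for $s=m$, and we use descending
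induction. Complexes supported on $Z_{m,s+1}$ are generated by pushforwards from it. The
quotient by these is the coherent category of the complement. By Lemma \ref{l:strata},
that category is generated by twists of the structure sheaf.

\emph{Step 2.} Represent a coherent $\sF$ by a bounded complex of graded $A$-modules in
degrees $\geq a$. Consider pairs $(m,\sF')$, where $\sF'\subset\sF$ is a subcomplex of
finitely generated graded $A_m$-modules. They form a filtered set, and:
\[
\sF=\colim_{(m,\sF')}A\otimes^L_{A_m}\sF'.
\]
By Lemma \ref{l:tor}, all terms lie in degrees $\geq a-nN$. As $\sF$ is coherent,
$\Hom(\sF,-)$ commutes with such a colimit. So $\sF$ is a direct summand of one term.
We conclude by Step 1 and \eqref{eq:bc}.
\end{proof}

\section{Coherent sheaves on $\sY_n$}\label{s:coh}

\subsection{Representations of $\fL\Gm$}

Let $\kappa\in\{0,1\}$. A \emph{representation of level $\kappa$} is a vector space with
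operators $j_m$, $m\in\bZ$, and an invertible operator $\sigma$, such that:
\[
[j_m,j_l]=\kappa m\delta_{m+l,0},\qquad\sigma j_m\sigma^{-1}=j_m+\kappa\delta_{m,0},
\]
and such that $t^m\mapsto j_m$, $m\geq0$, integrates to an action of $\fL^+\Gm$. For
$\kappa=0$ this is a representation of the group indscheme $\fL\Gm$, with $\sigma$ the
action of $t$. For $\kappa=1$ it is a representation of the Tate central extension.
\emph{Weights} are the eigenvalues of $-j_0$.

We say that a field $A$ has \emph{charge $q$}, and that a field $\omega$ is a
\emph{connection}, if:
\begin{align*}
[j_m,A(z)]&=qz^mA(z), & \sigma A(z)\sigma^{-1}&=z^qA(z),\\
[j_m,\omega(z)]&=mz^{m-1}, & \sigma\omega(z)\sigma^{-1}&=\omega(z)+z^{-1}.
\end{align*}

\subsection{Abelian categories}

Let $\cS$ be the category of $\fL\Gm$-equivariant discrete modules over functions on
$\sY_n'$. Explicitly, an object is a representation of level $0$ with mutually commuting
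fields $\omega,s_2,\dots,s_n,f$, where $\omega$ is a connection, $s_i$ has charge $0$, and
$f$ has charge $-1$, subject to $L_zf(z)=0$. Here $L_z$ is given by \eqref{eq:L}.

Define $\cS^+$ in the same way, retaining only the action of $\fL^+\Gm$. Define $\cS^\flat$
by retaining only the weight grading, and requiring the regular part $\omega_{reg}$ of
$\omega(z)$ to vanish. Objects of $\cS^\flat$ are unions of graded modules on the schemes
$\sZ^\flat_{N,r}$. All three are Grothendieck abelian categories.

\begin{lem}\label{l:reduce}
\begin{enumerate}
\item The forgetful functor $\cS\to\cS^+$ has an exact left adjoint:
\[
\pi_*M=k[\sigma^{\pm1},j_{-1},j_{-2},\dots]\otimes M.
\]
\item The functor $M\mapsto M/\omega_{reg}M$ is an equivalence $\cS^+\simeq\cS^\flat$.
\end{enumerate}
\end{lem}

\begin{proof}
The displayed space is the induced representation. The commutation rules extend each field
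to it uniquely. The relations continue to hold because they are gauge invariant. This gives
(1).

For (2), put $u(z)=\exp\int_0^z\omega_{reg}$. The coefficients of $u$ generate a copy of
$\sO(U)$ on which $U$ acts by translation. Hence $M=\sO(U)\otimes M^U$. If $A$ has charge $q$,
then $u^{-q}A$ commutes with $U$. These fields, together with $uLu^{-1}$, satisfy the defining
relations of $\cS^\flat$ on $M^U\simeq M/\omega_{reg}M$. The same formulas, read backwards,
give the inverse functor.
\end{proof}

We identify $\cS^+$ with $\cS^\flat$ from now on. The functor $\pi_*$ is pushforward to $\sY_n$.

\begin{defin}\label{d:indcoh}
Let $\Coh(\sY_n)\subset D^b(\cS)$ be generated by the objects $\pi_*\sF$ with
$\sF\in\Coh(\sZ^\flat_{N,r}/\Gm)$, for all $N$ and $r$. Let $\IndCoh^*(\sY_n)$ be its
ind-completion.
\end{defin}

Put $\sO_N=\sO_{\sZ^\flat_{N,0}}$ and $\sF_N(p)=\pi_*\sO_N(p)$. The operator $\sigma^r$ identifies
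$\pi_*\sO_{\sZ^\flat_{N,r}}(p)$ with $\sF_N(p)$. So Proposition \ref{p:gens} gives:

\begin{cor}\label{c:gens}
$\Coh(\sY_n)$ is generated by the objects $\sF_N(p)$, for $N\geq1$ and $p\in\bZ$.
\end{cor}

\subsection{Maps out of the generators}\label{ss:tate}

Fix $N$. For $\nu=(i,m)$ with $1\le i\le n$ and $m<-Ni$, let $u_\nu$ be the coefficient of $t^m$
in $a_i$, and let $D_\nu=t^m\partial^{n-i}$. Then:
\[
L=L_0+\sum_\nu u_\nu D_\nu,\qquad L_0(O)\subset t^{-nN}O.
\]
Put $e_l=\Res(t^lLf)$ and $f_+=\sum_{i\geq0}f_it^i$. For $l\geq nN$, we get:
\begin{equation}\label{eq:el}
e_l=\sum_{i<0}\Res(t^lLt^i)\,f_i+\sum_\nu\Res(t^lD_\nu f_+)\,u_\nu.
\end{equation}

Introduce odd variables $c_i$, $i<0$, and $\theta_\nu$, of cohomological degree $1$, and even
variables $y_l$, $l\geq nN$, of degree $2$. Give $c_i$ and $y_l$ weight $-1$, and $\theta_\nu$
weight $0$. Put $y=\sum y_lt^l$. For $\sG\in\cS^\flat$, let $T(\sG)$ be the weight zero part of
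$\sG\otimes k[c_i,\theta_\nu,y_l]$, with the differential:
\[
d_T=\sum_{i<0}f_ic_i+\sum_\nu u_\nu\theta_\nu+\sum_{i<0}\Res(yLt^i)\,\partial_{c_i}
+\sum_\nu\Res(yD_\nu f_+)\,\partial_{\theta_\nu}.
\]
These sums are finite on each vector, and $d_T^2=\sum y_le_l=0$ by \eqref{eq:el}.

\begin{prop}\label{p:tate}
There are natural isomorphisms $\mathrm H^iT(\sG)\simeq\Ext^i_{\cS^\flat}(\sO_N,\sG)$.
\end{prop}

\begin{proof}
The functor $T$ is exact, and $\mathrm H^0T=\Hom(\sO_N,-)$. It remains to show that
$\mathrm H^{>0}T$ vanishes on injectives. We use Tate's resolution \cite{Ta}.

Let $\sZ'=\sZ^\flat_{N',r'}$, with $N'\geq N$ and $r'\leq0$. Let $B$ be the Koszul DG algebra on the
functions $e_l$, $l<nN$, over $\sD^{\flat,\leq N'}\times t^{r'}O$. Let $v_\alpha$ list the finitely
many $f_i$, $i<0$, and $u_\nu$ that are nonzero on this space. The remaining equations of $\sZ'$ are
the $e_l$ with $nN\leq l<nN'-r'$, and \eqref{eq:el} writes them as $e_l=\sum m_{l\alpha}v_\alpha$.
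Adjoin variables with:
\[
d\epsilon_\alpha=v_\alpha,\qquad d\eta_l=e_l,\qquad
d\tau_l=\eta_l-\sum m_{l\alpha}\epsilon_\alpha.
\]
Corollary \ref{c:cl} gives $B[\epsilon]\simeq\sO_N$ and $B[\eta]\simeq\sO_{\sZ'}$. The algebra
$B[\eta,\epsilon,\tau]=B[\epsilon]\otimes k[\tau,d\tau]$ is quasi-isomorphic to $B[\epsilon]$, and it
is semi-free over $B[\eta]$. So its base change $\sO_{\sZ'}[\epsilon,\tau]$ is a free resolution of
$\sO_N$ on $\sZ'$.

Let $\sG'\subset\sG$ be the submodule killed by the ideal of $\sZ'$. Take $c_i,\theta_\nu$ dual to the
$\epsilon_\alpha$, and $y_l$ dual to $\pm\tau_l$. Then $\Hom(\sO_{\sZ'}[\epsilon,\tau],\sG')$ is a
subcomplex of $T(\sG)$, and these subcomplexes exhaust it. Thus:
\begin{equation}\label{eq:colim}
T(\sG)=\colim_{\sZ'}\RHom_{\sZ'/\Gm}(\sO_N,\sG').
\end{equation}
If $\sG$ is injective, so is each $\sG'$ on $\sZ'/\Gm$, which gives the claim.
\end{proof}

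\begin{rem}
The recipe of \cite[\S4]{HR} is to take the colimit of the ind-completions of
$\Coh(\sZ_{N,r}^\flat/\Gm)$, and then to pass to weak invariants for $\fL\Gm/\fL^+\Gm$. The result is
compactly generated by the averages of coherent complexes. It has a $t$-structure with heart $\cS$, on
which averaging is $\pi_*$. (The semi-coherence used there is Step 2 of Proposition \ref{p:gens}.) By
adjunction, maps from $\sF_N(0)$ to $\sG\in\cS$ in that category are given by the right hand side of
\eqref{eq:colim}. So Proposition \ref{p:tate} shows that this recipe agrees with Definition
\ref{d:indcoh}.
\end{rem}

\section{$\sW$-algebras and Clifford algebras}\label{s:w}

\subsection{Free fermions}

Let $\Lambda$ be the semi-infinite wedge space of $K$. It contains the vectors
$|e\rangle=t^e\wedge t^{e+1}\wedge\cdots$. Let $c_i$ be wedging with $t^i$, and let $b_i$ be the dual
contraction. Put:
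\[
c(z)=\sum c_iz^{-i-1},\qquad b(z)=\sum b_iz^i,\qquad j(z)=\sum j_mz^{-m-1}=\no{c(z)b(z)}.
\]
With $\sigma$ the shift $t^i\mapsto t^{i+1}$, this is a representation of level $1$. The vector
$|e\rangle$ has weight $e$. The fields $c$ and $b$ have charges $1$ and $-1$, and $j$ is a connection.
The boson--fermion correspondence \cite[\S14.10]{Kac} gives $\partial b=-\no{jb}$ and:
\begin{equation}\label{eq:bf}
b(z)c(w)=\frac{\Gamma(z,w)}{z-w},\qquad c(w)b(z)=\frac{\Gamma(z,w)}{w-z},\qquad
\Gamma(z,w)=\no{\exp\Big(-\int_w^zj\Big)}.
\end{equation}
Normal ordering of Heisenberg fields places the modes with $m\geq0$ on the right.

\subsection{Two categories}

Let $\cW$ be the category of vector spaces with fields $H,E,F,S_2,\dots,S_n$ satisfying the following
relations, in which $S_0=1$ and $S_1=0$. The $S_i$ commute with all the fields, and:
\begin{equation}\label{eq:w1}
\begin{gathered}
{}[E(z),E(w)]=[F(z),F(w)]=0,\qquad[H(z),H(w)]=-\partial_w\delta(z-w),\\
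[H(z),E(w)]=E(w)\delta(z-w),\qquad[H(z),F(w)]=-F(w)\delta(z-w),
\end{gathered}
\end{equation}
\begin{equation}\label{eq:w2}
\frac{E(z)F(w)}{z-w}+\frac{F(w)E(z)}{w-z}
=\sum_{i=0}^nS_i(z)\,\no{(\partial_z+H(z))^{n-i}}\,\delta(z-w).
\end{equation}
The last relation prescribes the singular and constant terms in the operator product of $E$ and $F$.

Let $\cC$ be the category of representations of level $1$ with a connection $\omega$ and fields
$s_2,\dots,s_n$, $\psi$, $\psi^*$, of charges $0$, $1$, $-1$ respectively. We require that $\omega$ and
the $s_i$ commute with all these fields, and that:
\begin{equation}\label{eq:cl}
\{\psi(z),\psi(w)\}=\{\psi^*(z),\psi^*(w)\}=0,\qquad\{\psi^*(z),\psi(w)\}=L_z\delta(z-w).
\end{equation}
Define $\cC^+$ and $\cC^\flat$ as before. Lemma \ref{l:reduce} holds for them, with the same proof.

\begin{prop}\label{p:ks}
There is an equivalence $\cW\simeq\cC$ given by $V\mapsto V\otimes\Lambda$ and:
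\[
\psi=F\otimes c,\qquad\psi^*=E\otimes b,\qquad\omega=H+j,\qquad s_i=S_i.
\]
\end{prop}

\begin{proof}
\emph{Step 1.} By the Stone--von Neumann theorem \cite[Lemma 9.13]{Kac}, every representation of level
$1$ is canonically $V\otimes\Lambda$, where $V$ is the space of $\fL^+\Gm$-invariants.

The space $\Lambda$ is generated from $|0\rangle$ by $\sigma^{\pm1}$ and the $j_m$, and similarly for its
restricted dual. So a field $X$ of charge $q$ on $V\otimes\Lambda$ is determined by the single matrix
coefficient $A(z)=\langle-q|X(z)|0\rangle$, which is a field on $V$. For $q=1,-1,0$, it follows that $X$
is $A\otimes c$, $A\otimes b$, $A\otimes1$ respectively. The difference of a connection and $j$ has charge
$0$. Thus our formulas give a bijection between the two kinds of collections of fields. It remains to
compare the relations.

\emph{Step 2.} Centrality of $s_i$ is equivalent to that of $S_i$. Centrality of $\omega$ is then
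equivalent to the relations involving $H$ in \eqref{eq:w1}.

Next, $\{\psi(z),\psi(w)\}=[F(z),F(w)]\otimes c(z)c(w)$. If this vanishes, then $(z-w)[F(z),F(w)]=0$,
because $\langle-2|c(z)c(w)|0\rangle=\pm(z-w)$. So the commutator has the form $A(w)\delta(z-w)$. This
expression is symmetric in $z$ and $w$, while the commutator is skew, so it is zero. The converse is clear,
and the same argument applies to $E$.

\emph{Step 3.} By \eqref{eq:bf}, $\{\psi^*(z),\psi(w)\}$ is the left hand side of \eqref{eq:w2} tensored
with $\Gamma(z,w)$.

The modes of $\omega=H+j$ commute, so $L_z$ equals its normal ordering. Under normal ordering, $H$ and $j$
behave as commuting variables. As such, they satisfy
$\partial_z+H(z)+j(z)=\Gamma\circ(\partial_z+H(z))\circ\Gamma^{-1}$, and
$\Gamma^{-1}\delta(z-w)=\delta(z-w)$. Hence $L_z\delta(z-w)$ is the right hand side of \eqref{eq:w2}
tensored with $\Gamma(z,w)$. Since $\langle0|\Gamma|0\rangle=1$, the last relation in \eqref{eq:cl} is
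equivalent to \eqref{eq:w2}.
\end{proof}

\subsection{Identification of $\cW$}

For $n=1$, relation \eqref{eq:w2} says that $E(z)F(w)\sim-(z-w)^{-1}$ and $H=\no{EF}$. This is the
$\beta\gamma$-system. For $n=2$, it reads:
\[
E(z)F(w)=\frac2{(z-w)^2}-\frac{2H(w)}{z-w}+(S_2+\no{H^2}-\partial H)(w)+O(z-w).
\]
So $(e,h,f)=(E,2H,-F)$ are $\mathfrak{sl}_2$ currents of level $-2$, and $-S_2$ is the Segal--Sugawara
field.

For larger $n$, we quote one result. Let $\Pi$ be the half lattice vertex algebra. It is generated by a
Heisenberg field $H$ as in \eqref{eq:w1} and mutually inverse commuting fields $\gamma^{\pm1}$, with
$[H(z),\gamma(w)]=-\gamma(w)\delta(z-w)$. Let $\mathfrak z$ be the commutative vertex algebra of differential
polynomials in $S_2,\dots,S_n$.

\begin{thm}[{\cite{FS}, \cite[\S\S3--4]{GK}}]\label{t:gk}
For $n\geq2$, the algebra $\sW_n$ is isomorphic to the vertex subalgebra of $\mathfrak z\otimes\Pi$ that is
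freely generated by $H,S_2,\dots,S_{n-1}$ and:
\[
F=\gamma,\qquad E=\sum_{i=0}^nS_i\,(\partial+H_{(-1)})^{n-i}\gamma^{-1}.
\]
It contains $\mathfrak z$ as the Feigin--Frenkel center, with universal oper $\sum S_i\partial^{n-i}$.
\end{thm}

We have interchanged the names $E$ and $F$, and adjusted signs, relative to these sources.

\begin{cor}
$\cW$ is the abelian category of all smooth $\sW_n$-modules.
\end{cor}

\begin{proof}
On $\mathfrak z\otimes\Pi\otimes\Lambda$, the fields $\psi=\gamma\otimes c$ and $\psi_0^*=\gamma^{-1}\otimes b$
commute with $\omega=H+j$ and are free fermions. From $\partial b=-\no{jb}$ we get $E\otimes b=L\psi_0^*$. So
\eqref{eq:cl} holds. By Proposition \ref{p:ks}, the fields of Theorem \ref{t:gk} satisfy \eqref{eq:w1} and
\eqref{eq:w2}.

These relations list all operator products among the free generators, and express $S_n$ through them. A module
over a freely generated vertex algebra is the same as a collection of fields with the operator products of the
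generators \cite{DK}.
\end{proof}

\subsection{Compact generators}\label{ss:wgens}

For $N\geq1$ and $p\in\bZ$, let $\bW_{N,p}\in\cW$ be the universal module with a vector on which:
\begin{equation}\label{eq:poles}
H,\ S_i,\ F,\ E\quad\text{have poles of order at most}\quad N,\ Ni,\ p,\ nN-p.
\end{equation}
These are the generalized vacuum modules and their spectral flows. Lemma \ref{l:wp} constructs them.

\begin{defin}\label{d:wmod}
Let $\sW_n\Mod$ be the ind-completion of the subcategory of $D^b(\cW)$ generated by the modules $\bW_{N,p}$.
\end{defin}

This follows the definition for principal $\sW$-algebras in \cite{R1}.

For $x,y\in K$, put $\psi[x]=\Res(x\psi)$ and $\psi^*[y]=\Res(y\psi^*)$. Then \eqref{eq:cl} becomes:
\begin{equation}\label{eq:bracket}
\{\psi^*[y],\psi[x]\}=\Res(yLx).
\end{equation}
This is an affine linear function of $L$. So the affine linear functions on $\sD^\flat$, together with $\psi[K]$
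and $\psi^*[K]$, form a topological Lie superalgebra $\mathfrak c$. The category $\cC^\flat$ consists of its graded
smooth modules on which the constant function $1$ acts as the identity.

Let $\mathfrak n\subset\mathfrak c$ be the sum of $\psi[O]$, $\psi^*[t^{nN}O]$, and the functions vanishing on
$\sD^{\flat,\leq N}$. It is a linearly compact open subalgebra. Let $P_N\in\cC^\flat$ be induced from its trivial
representation, placed in weight $0$. Put $R=\sO(\sD^{\flat,\leq N})$. By the PBW theorem, $P_N$ is a free
$R$-module with basis:
\begin{equation}\label{eq:pbw}
\psi[t^{i_1}]\cdots\psi[t^{i_a}]\,\psi^*[t^{l_1}]\cdots\psi^*[t^{l_b}]\cdot1,\qquad
i_1<\dots<i_a<0,\quad l_1<\dots<l_b<nN.
\end{equation}

\begin{lem}\label{l:wp}
Under $\cW\simeq\cC$, the object $\pi_*P_N(p)$ corresponds to $\bW_{N,p}$.
\end{lem}

\begin{proof}
A map $\pi_*P_N(p)\to V\otimes\Lambda$ is a $U$-invariant vector of weight $-p$ on which $\omega,s_i,\psi,\psi^*$ have
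poles of order at most $N,Ni,0,nN$. The $U$-invariant vectors of weight $-p$ are the $v\otimes|{-p}\rangle$. The series
$j(z)|{-p}\rangle$ has at most a simple pole, while $c(z)|{-p}\rangle$ and $b(z)|{-p}\rangle$ have valuations exactly $p$
and $-p$. So these conditions amount to \eqref{eq:poles} for $v$.
\end{proof}

\begin{rem}\label{r:small}
By \eqref{eq:bracket}, the bound on the pole of $a_n$ follows from the other bounds. So for $n=2$, the module $\bW_{N,p}$
is induced from the trivial representation of $t^{2N-p}Oe+t^NOh+t^pOf$. By Chevalley resolutions, these modules generate
the same subcategory as the $\bW_{N,N}$ do. Hence $\sW_2\Mod$ is the category $\widehat{\mathfrak{sl}}_2\Mod_{crit}$ of
\cite{FG2,R2}.

Likewise, for $n=1$, the module $\bW_{N,p}$ corresponds to the sheaf of differential operators on $t^{-p}O/t^{N-p}O$.
These are the usual compact generators of $D^!(\fL\bA^1)$.
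\end{rem}

\section{Spectral realization of $\sW_n$-modules}\label{s:functor}

\subsection{Construction of the functor}

Let $\sG\in\cS$. On $\sG\otimes\Lambda$, consider the operator:
\[
Q=\Res f(z)c(z)=\sum_if_i\otimes c_i.
\]
The sum is finite on each vector. The operator $Q$ squares to zero and anticommutes with $c(z)$. It commutes with the
diagonal level $1$ action, since $f$ and $c$ have opposite charges. The equation defining $\sY_n$ says exactly that:
\[
\{Q,L_zb(z)\}=L_zf(z)=0.
\]
Moreover, the fields $c(z)$ and $L_zb(z)$ have charges $1$ and $-1$, and they satisfy \eqref{eq:cl}.

Let $\sG_d$ be the weight $d$ part of $\sG$. We make $\sG_d\otimes\Lambda$ an object of $\cC$ by setting:
\[
\psi(z)=(-1)^dc(z),\qquad\psi^*(z)=(-1)^dL_zb(z).
\]
We obtain a complex in $\cC\simeq\cW$, with $\sG_d\otimes\Lambda$ in degree $d$:
\[
\Phi(\sG)=\big(\cdots\xrightarrow{Q}\sG_d\otimes\Lambda\xrightarrow{Q}\sG_{d+1}\otimes\Lambda
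\xrightarrow{Q}\cdots\big).
\]
This construction is exact in $\sG$, so totalization defines a DG functor:
\[
\Phi:D^b(\cS)\to D(\cC)\simeq D(\cW).
\]

The same formulas define $\Phi$ on $\cS^+$ and $\cS^\flat$. These functors commute with the forgetful functors and with
the equivalences of Lemma \ref{l:reduce}(2). They also commute with $\pi_*$. Indeed, the natural map
$\pi_*(\sG\otimes\Lambda)\to(\pi_*\sG)\otimes\Lambda$ is bijective, by the tensor identity for the Hopf algebra
$k[\sigma^{\pm1},j_{-1},j_{-2},\dots]$.

\subsection{Images of the generators}

We identify $\Lambda$ with the exterior algebra on $c_i$, $i<0$, and $b_i$, $i\geq0$, with $|0\rangle$ as its unit.

\begin{prop}\label{p:image}
The vector $1\otimes|0\rangle$ defines a quasi-isomorphism $P_N\to\Phi(\sO_N)$. Consequently:
\[
\Phi(\sF_N(p))\simeq\bW_{N,p}[p].
\]
\end{prop}

\begin{proof}
This vector is killed by $Q$ and by $\psi[O]$. We have:
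\[
\psi^*[t^l](1\otimes|0\rangle)=\zeta_l:=\sum_{i\geq0}\Res(t^lLt^i)\,b_i,
\]
which vanishes for $l\geq nN$. So the map is defined.

As a complex, $\Phi(\sO_N)=k[c_{<0}]\otimes\sO_N[b_{\geq0}]$, with $Qb_i=f_i$. Introduce odd variables $\eta_l$, $l<nN$,
with $Q\eta_l=e_l$, and consider the maps of DG algebras:
\[
\sO_N[b_{\geq0}]\longleftarrow R[f_{\geq0},\eta,b_{\geq0}]\longrightarrow R[\eta].
\]
The left map kills $\eta$, and is a quasi-isomorphism by Corollary \ref{c:cl}. The right map kills $f$ and $b$, and is a
quasi-isomorphism by exactness of the Koszul complex. The differential on $R[\eta]$ is zero.

The elements $\zeta_l-\eta_l$ are cycles, and they map to $\zeta_l$ and $-\eta_l$. So the cohomology of $\Phi(\sO_N)$ is the
exterior algebra over $R$ on the $c_i$, $i<0$, and the $\zeta_l$, $l<nN$. Up to signs, its monomial basis is the image of
\eqref{eq:pbw}. This proves the first claim.

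Twisting gives $P_N(p)[p]\simeq\Phi(\sO_N(p))$. Now apply $\pi_*$ and Lemma \ref{l:wp}.
\end{proof}

\section{Compatibility with class field theory}\label{s:cft}

The group $\fL\Gm$ acts on $\cW$: the twist $V^g$ of $V$ is obtained by replacing $(E,F,H)$ with
$(g^{-1}E,\,gF,\,H+g'/g)$. For $n=2$, this is the action of the loop group of the Cartan subgroup of $PGL_2$.

Let $\hat g$ be a lift of $g$ to an operator on $\Lambda$, and let $v(g)$ be the valuation. The formula:
\[
\lambda_g(h)=(-1)^{v(g)v(h)}\,\hat h\hat g\hat h^{-1}\hat g^{-1}
\]
defines a character of $\fL\Gm$ of weight $v(g)$, namely the Contou-Carr\`ere symbol \cite{BBE}. The resulting line bundle on
$\LocSys_{\Gm}$ is the one attached to $g$ by local class field theory. Here $g$ may be a point of constant valuation over any
commutative ring, to which we then extend scalars.

\begin{prop}\label{p:cft}
Let $\sG\in\cS$.
\begin{enumerate}
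\item The central field $S_i$ acts on $\Phi(\sG)$ through the function $s_i$ on opers.
\item There is a natural isomorphism of complexes $\Phi(\sG\otimes\lambda_g)\simeq\Phi(\sG)^g[-v(g)]$.
\item The current $H+j$, which generates the twisting action after its level is cancelled by $\Lambda$, acts through the
connection form $\omega$ of the rank one local system.
\end{enumerate}
\end{prop}

\begin{proof}
Parts (1) and (3) hold by construction.

Up to the shift by $v(g)$, the complex $\Phi(\sG\otimes\lambda_g)$ is obtained from $\Phi(\sG)$ by multiplying the group action
by $\lambda_g$, and the fields $\psi,\psi^*$ by $(-1)^{v(g)}$. Conjugation by $(-1)^{v(g)j_0}$ removes this sign, together with
the sign in the definition of $\lambda_g$. Now write each term as $V\otimes\Lambda$ and conjugate by $1\otimes\hat g$. This
restores the original group action, and replaces $(b,c,j)$ by $(g^{-1}b,\,gc,\,j+g'/g)$. By Proposition \ref{p:ks}, the result
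corresponds to $V^g$.
\end{proof}

\section{Fully faithfulness}\label{s:ff}

\subsection{Overview}

By adjunction, it will be enough to compare maps in $\cS^\flat$ and $\cC^\flat$.

\begin{prop}\label{p:ff}
Suppose the weights of $\sG\in\cS^\flat$ are bounded below. Then for all $i$, $N$ and $p$, the functor $\Phi$ induces an
isomorphism:
\[
\Ext^i_{\cS^\flat}(\sO_N(p),\sG)\to\Hom_{D(\cC^\flat)}\big(\Phi(\sO_N(p)),\Phi(\sG)[i]\big).
\]
\end{prop}

The rest of this section is the proof. Twisting by $(p)$ commutes with $\Phi$ up to an autoequivalence of the target, so we
take $p=0$. By Proposition \ref{p:image}, we may replace $\Phi(\sO_N)$ with $P_N$. We use the notation of \S\ref{ss:tate}.

\subsection{The Chevalley complex}

Let $M$ be a bounded below complex in $\cC^\flat$. Induction from $\mathfrak n$ is exact, so Shapiro's lemma identifies
$\RHom(P_N,M)$ with the weight zero part of the continuous Chevalley complex of $\mathfrak n$ with coefficients in $M$.

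The algebra $\mathfrak n$ has the topological basis $u_\nu$, $-\psi[t^i]$ for $i\geq0$, and $\psi^*[t^l]$ for $l\geq nN$. Let
$\theta_\nu,x_i,y_l$ be the dual generators of the Chevalley algebra. The $\theta_\nu$ are odd of weight $0$, while $x_i$ and
$y_l$ are even of weights $1$ and $-1$. Put $x=\sum_{i\ge0} x_it^i$. By \eqref{eq:bracket}, the Chevalley differential is:
\[
\sum_\nu u_\nu\theta_\nu-\psi[x]+\psi^*[y]+\sum_\nu\Res(yD_\nu x)\,\partial_{\theta_\nu}.
\]

We take $M=\Phi(\sG)$, which is bounded below by hypothesis. The signs of totalization cancel the signs $(-1)^d$ in the
definition of $\Phi$. We find that $\RHom(P_N,\Phi(\sG))$ is the weight zero part $C$ of
$\sG\otimes\Lambda\otimes k[\theta,x,y]$, with the differential:
\[
d=\sum_if_ic_i-\sum_{i\geq0}x_ic_i+\sum_i\Res(yLt^i)\,b_i+\sum_\nu u_\nu\theta_\nu
+\sum_\nu\Res(yD_\nu x)\,\partial_{\theta_\nu}.
\]
Here the $\theta_\nu$ anticommute with the $b_i$ and $c_i$. On $\Lambda=k[c_{<0},b_{\geq0}]$, we have $c_i=\partial_{b_i}$ for
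$i\geq0$, and $b_i=\partial_{c_i}$ for $i<0$.

The total degree of a monomial is its weight in $\sG$ plus $\#\theta+\#x+\#y$. In weight zero, this equals
$\#c-\#b+\#\theta+2\#y$.

\subsection{Splitting the differential}

Put $\xi_i=f_i-x_i$ for $i\geq0$, and $\xi=\sum\xi_it^i$. The module $\sG\otimes k[x]$ is the direct sum of the translates of
$\sG$ by the monomials in the $\xi_i$. So $C$ is the weight zero part of:
\begin{equation}\label{eq:split}
k[\xi_{\ge0},b_{\geq0}]\otimes\big(\sG\otimes k[c_{<0},\theta,y]\big).
\end{equation}
The first factor carries the Koszul differential $d_0=\sum_{i\geq0}\xi_i\partial_{b_i}$, whose cohomology is $k$. The second
carries $d_T$. Define:
\[
\beta_\nu=\sum_{i\geq0}\Res(yD_\nu t^i)\,b_i,\qquad\rho=\sum_\nu\beta_\nu\,\partial_{\theta_\nu}.
\]
Each $\beta_\nu$ is a finite sum. The operator $\rho$ preserves degree and weight. It is locally nilpotent, as it lowers
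$\#\theta$.

\begin{lem}\label{l:conj}
We have $d=e^\rho(d_0+d_T)e^{-\rho}$.
\end{lem}

\begin{proof}
We have $x=f_+-\xi$, and $\Res(yL_0t^i)=0$ for $i\geq0$. Therefore:
\[
d-d_0-d_T=\sum_\nu u_\nu\beta_\nu-\sum_\nu\Res(yD_\nu\xi)\,\partial_{\theta_\nu}.
\]
On the other hand:
\[
\{d_0,\beta_\nu\}=\Res(yD_\nu\xi),\qquad\{d_T,\partial_{\theta_\nu}\}=u_\nu,\qquad
\{d_0,\partial_{\theta_\nu}\}=\{d_T,\beta_\nu\}=0.
\]
Hence $d-d_0-d_T=[\rho,d_0+d_T]$. This operator commutes with $\rho$, because the $\beta_\nu$ and $\partial_{\theta_\nu}$ all
anticommute with one another.
\end{proof}

By \eqref{eq:split} and the lemma, $e^\rho$ restricts to a quasi-isomorphism $T(\sG)\to C$. So, naturally in $\sG$:
\begin{equation}\label{eq:same}
\Hom(P_N,\Phi(\sG)[i])\simeq\mathrm H^iT(\sG).
\end{equation}

\subsection{Conclusion}

By \eqref{eq:same} and Proposition \ref{p:tate}, the two sides of Proposition \ref{p:ff} are isomorphic. We still have to check
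that the map induced by $\Phi$ is an isomorphism.

This map is a morphism of $\delta$-functors on the abelian category of objects of $\cS^\flat$ with weights bounded below. Both
functors vanish for $i<0$.

They are also effaceable for $i>0$. Indeed, embed $\sG$ in an injective $I\in\cS^\flat$. For $m\gg0$, it lands in the submodule
$I_{\geq-m}$ of weights at least $-m$. Since $T$ involves only non-negative weights, $T(I_{\geq-m})=T(I)$, and this has no higher
cohomology.

So both $\delta$-functors are universal, and it suffices to treat $i=0$. A map $\sO_N\to\sG$ is a vector $v\in\mathrm H^0T(\sG)$,
and $\Phi$ sends it to the class of $v\otimes|0\rangle\in C$. As $\rho$ kills this element, it corresponds to $v$ under
\eqref{eq:same}. This proves Proposition \ref{p:ff}. \qed

\section{Proof of the main theorem}\label{s:main}

\subsection{The equivalence}

\begin{thm}\label{t:precise}
The restriction of $\Phi$ to $\Coh(\sY_n)$ extends to an equivalence:
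\[
\Phi:\IndCoh^*(\sY_n)\xrightarrow{\ \simeq\ }\sW_n\Mod.
\]
It sends $\sF_N(p)$ to $\bW_{N,p}[p]$, and it has the compatibilities of Proposition \ref{p:cft}.
\end{thm}

\begin{proof}
Let $\sG=\sF_{N'}(p')$. Its weights are at least $-p'$. The functors $\pi_*$ and their right adjoints are exact, so they remain
adjoint on derived categories. Both commute with $\Phi$. Therefore the map:
\[
\RHom_{\cS}(\sF_N(p),\sG)\to\RHom_{\cC}(\Phi(\sF_N(p)),\Phi(\sG))
\]
is identified with the map:
\[
\RHom_{\cS^\flat}(\sO_N(p),\sG)\to\RHom_{\cC^\flat}(\Phi(\sO_N(p)),\Phi(\sG)).
\]
This is an isomorphism by Proposition \ref{p:ff}.

By Corollary \ref{c:gens}, $\Phi$ is fully faithful on $\Coh(\sY_n)$. By Proposition \ref{p:image}, its essential image is the
subcategory generated by the $\bW_{N,p}$. Passing to ind-completions gives the theorem.
\end{proof}

Theorem \ref{t:sl2} follows by Remark \ref{r:small}.

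\subsection{The functional equation}

Let $\chi^\vee=(-1)^n\chi^t$ be the dual oper, where $t$ denotes the formal transpose.

\begin{cor}\label{c:fe}
There is an autoequivalence of $\IndCoh^*(\sY_n)$ that lies over $\chi\mapsto\chi^\vee$ and sends $\sF_N(p)$ to
$\sF_N(nN-p)[2p-nN]$.
\end{cor}

\begin{proof}
For any differential operator $M$, we have $M_w\delta(z-w)=M^t_z\delta(z-w)$. Exchanging $z$ and $w$ in \eqref{eq:w2} therefore
shows that the substitution:
\[
(E,F,H,\chi)\mapsto(F,\,(-1)^nE,\,-H,\,\chi^\vee)
\]
preserves the relations of $\cW$. By \eqref{eq:poles}, it exchanges $\bW_{N,p}$ and $\bW_{N,nN-p}$. Now apply Theorem
\ref{t:precise}.
\end{proof}

For $n=1$, this autoequivalence is the Fourier transform on $\fL\bA^1$, as in Tate's functional equation. For $n=2$, it is the
action of the Weyl element, as in Hecke's.

\end{document}
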